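\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Construction}[Thm]{Construction}
\newtheorem{qst}[Thm]{Question}
\newtheorem{rmk}[Thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
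\newcommand{\spec}{\operatorname{sp}}

\title{A simple nuclear C*-algebra with no symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite dimensional simple separable unital nuclear $C^*$-algebra on which every continuous action of a compact group is trivial, and which has no proper subalgebra of finite index. The same method answers a question of Blackadar: there is a simple AH algebra whose Elliott invariant has an automorphism of order two which lifts to the algebra, but has no lift of order two.
\end{abstract}

\maketitle

The unital simple $C^*$-algebras covered by the classification theorem are highly symmetric. Every automorphism of the Elliott invariant $\Ell(A)$ of such an algebra comes from an automorphism of $A$ (see \cite{CGSTW}). Moreover, $A$ absorbs the Jiang-Su algebra $\cZ\cong\cZ^{\otimes\infty}$ of \cite{JS}, so every countable group acts faithfully on $A$ by permuting tensor factors. Hirshberg and Phillips \cite{HP} showed that the first statement fails without $\cZ$-stability. They found a simple AH algebra and a flip of its invariant which cannot be lifted, because a lift would exchange two corners with different radii of comparison. Such an argument gives no information on automorphisms which act trivially on the invariant, and their algebra still has automorphisms of every finite order. Their paper ends with a question of Blackadar. Can an order two automorphism of the invariant of a simple separable stably finite unital nuclear $C^*$-algebra lift to an automorphism, but not to one of order two? (For positive results on lifting in the classifiable case, see \cite{BS,Zh}.)

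We show here that the loss of symmetry can be complete. Our main result, Theorem~\ref{T_Main}, provides an infinite dimensional simple unital approximately subhomogeneous (ASH) algebra $A$ such that $\Aut(A)$ has no nontrivial compact subgroup. In particular, the identity is the only automorphism of finite order, inner or outer. Furthermore, $A$ has no proper subalgebra of finite index in the sense of Watatani \cite{Wa}. We know of no earlier infinite dimensional simple separable unital $C^*$-algebra with either property, nuclear or not. The closest analogs are the II$_1$ factors without outer automorphisms of \cite{IPP}, and those without nontrivial finite index subfactors of \cite{Va}. Those factors are necessarily nonamenable. Our algebra has the Elliott invariant of $\cZ$, and its trace generates the hyperfinite factor.

One can also retain a chosen amount of symmetry. By Theorem~\ref{T_Prescribed}, for any finite groups $G\subset G'$ there is a simple unital ASH algebra with $G'\subset\Aut(\Ell(A))$ such that the automorphisms of $\Ell(A)$ which lift are exactly those in $G$, and the compact groups which act faithfully on $A$ are exactly the subgroups of $G$. Theorem~\ref{T_Blackadar} answers Blackadar's question affirmatively, with an AH algebra. The question goes on to ask whether an example can be AH and also have stable rank one. We do not obtain stable rank one.

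Here is an outline of the method. As in Villadsen's second construction \cite{Vi}, the spectrum of the building block $A_{n+1}$ contains a piece $X_n\times\CP^N$, over which the connecting map has the form
\[
a\longmapsto
\begin{pmatrix} a(x) & 0\\ 0 & \psi(a)(x)\otimes 1_L \end{pmatrix},
\]
with $L$ the tautological line bundle. Following the upper left corners through all stages, we get irreducible representations $\Pi_x$ of the direct limit, each with an increasing sequence of finite dimensional subspaces. An Euler class forces these subspaces to reduce a limited number of arbitrary elements of the limit, for a cohomologically large set of parameters~$x$. This idea is due to Villadsen. It was developed recently by Elliott, Li, and Niu \cite{ELN}, following Toms \cite{To1}, and by Toms \cite{To2} for corners of higher rank. Our new step is to add at each stage a second piece $K_n\times\CP^{N'}$, with $K_n\subset X_n$ and $N'$ much larger than $N$. Over $K_n$, many more elements can be reduced. This marks $K_n$ in a way that every homomorphism $\ph\colon A\to M_d(A)$ must respect. With enough markers, $\Pi_x\circ\ph$ is a multiple of $\Pi_x$ for a large set of $x$.

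Consequently, a compact group of automorphisms, or a subalgebra of finite index, yields a decomposition of the building blocks over a large set. We arrange that the building blocks have quotients which behave like division algebras of degrees $2^k$ and $3^k$, and which continue to do so over large sets. An eigenvalue of the automorphism then has order both a power of $2$ and a power of $3$, and similarly for the index of the subalgebra.

Section~\ref{S_Rigid} proves the rigidity of the representations $\Pi_x$, and Section~\ref{S_Large} studies large sets. In Section~\ref{S_Systems} we build direct systems to which these results apply. The theorems are stated and proved in Section~\ref{S_Main}.

\section{Representations which homomorphisms cannot move}\label{S_Rigid}

A \emph{matrix bundle} is a locally trivial bundle $\cC$ of full matrix algebras, of locally constant size. Its section algebra is $\Gamma(\cC)$. The normalized trace on a matrix algebra is $\tr$, and $L$ is the tautological line bundle on a complex projective space. We usually suppress pullbacks, as well as the maps in a direct system, which need not be injective.

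We use the following standard facts about compact spaces. A K-theory class which vanishes on a closed set vanishes on a closed neighborhood of it. If $\eta_1$ and $\eta_2$ vanish on closed sets $B_1$ and $B_2$, then $\eta_1\eta_2$ vanishes on $B_1\cup B_2$. Also, $K^0(Z\times\CP^N)=K^0(Z)[\zeta]/(\zeta^{N+1})$, with $\zeta=1-[L]$. Finally, we need Ostrand's theorem \cite[Theorem 1]{Os}, in the following form. Given an open cover of a compact metric space $Z$ and an integer $k>\dim Z$, there are $k$ finite families of closed sets such that each set lies in a member of the cover, the sets in each family are pairwise disjoint, and each point is covered by at least $k-\dim Z$ of the families.

We first list the properties of a direct system which produce rigidity. For Theorem~\ref{T_Main}, the group $G$ below can be taken to be trivial.

\begin{Construction}\label{C_Gen}
Let $G$ be a finite group. We consider a direct system $A_1\to A_2\to\cdots$ of separable unital $C^*$-algebras with actions of $G$ and unital equivariant maps. Its limit is $A$, and all the actions are called $\gamma$. We assume the following.
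\begin{enumerate}
\item\label{C_X}
For each $n$ there are a finite CW complex $X_n$ with a free action of $G$, an equivariant matrix bundle $\cC_n$ over $X_n$, and an equivariant surjection $q_n\colon A_n\to\Gamma(\cC_n)$. For $x\in X_n$, we let $\pi_x$ be the irreducible representation $a\mapsto q_n(a)(x)$, and we let $r(n)$ be the largest of the dimensions of these representations.

\item\label{C_Plus}
There are positive integers $s(n)$, $N(n)$, $N'(n)$ and a closed invariant set $K_n\subset X_n$ such that
\[
X_{n+1}^+=\bigl(X_n\times\CP^{N(n)}\bigr)\amalg\bigl(K_n\times\CP^{N'(n)}\bigr)
\]
is a closed and open invariant subset of $X_{n+1}$. Over this set,
\[
\cC_{n+1}=\cC_n\otimes\End\bigl(\C\oplus L^{\oplus s(n)}\bigr).
\]
The group acts trivially on the second factors. We write $p_n\colon X_{n+1}^+\to X_n$ for the projection.

\item\label{C_S}
The connecting map is a composition of unital homomorphisms
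\[
A_n\longrightarrow S_n\longrightarrow S_n'\longrightarrow A_{n+1}.
\]
The algebras $S_n$ and $S_n'$ have finite selfadjoint generating sets $\Sigma_n$ and $\Sigma_n'$ containing~$1$. The map $q_n$ extends to a homomorphism $S_n\to\Gamma(\cC_n)$, so that each $\pi_x$ is a representation of $S_n$. Call a representation of $S_n$ or $S_n'$ \emph{small} if it is irreducible and has dimension at most $n\,r(n)$. Then:
\begin{enumerate}
\item\label{C_Sa}
The small representations of $S_n$ are the $\pi_x$ for $x\in X_n$.
\item\label{C_Sb}
Every small representation of $S_n'$ restricts on $S_n$ to $\pi_x$ for some $x\in K_n$.
\item\label{C_Sc}
For $y\in X_{n+1}^+$ and $a\in S_n$, the element $q_{n+1}(a)(y)$ is diagonal with respect to $\C\oplus L^{\oplus s(n)}$, with first entry $q_n(a)(p_n(y))$. The representation of $S_n$ given by the second entry has no small subrepresentation. For $y\in X_{n+1}\setminus X_{n+1}^+$, the restriction of $\pi_y$ to $S_n$ has no small subrepresentation.
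\end{enumerate}

\item\label{C_Growth}
With
\[
b(n)=s(n)r(n)^2(\dim X_n+1),\qquad
c(n)=n^2b(n)\Bigl(\sum_{j\leq n}|\Sigma_j|+\sum_{j<n}|\Sigma_j'|\Bigr),
\]
we have
\[
N(n)\geq 2^{n+4}(2\dim X_n+3)c(n),\qquad N'(n)\geq c(n)+n^2b(n)|\Sigma_n'|.
\]

\item\label{C_Mark}
Let $l\geq2$. Call a closed set $K\subset X_{l-1}\times\CP^{N(l-1)}\subset X_l$ a \emph{marker} if
\begin{equation}\label{E_Marker}
K_j=K\times\CP^{N(l)}\times\cdots\times\CP^{N(j-1)}
\end{equation}
for infinitely many $j$. For every $z\in X_{l-1}\times\CP^{N(l-1)}$ and every neighborhood $U$ of $Gz$, there are markers $K$ and $K'$ such that $K\cap K'$ is a neighborhood of $z$ contained in $U$.
\end{enumerate}
\end{Construction}

We fix such a system for this section and the next, and give each $X_n$ an invariant metric. Note that $\dim X_n$ increases with $n$.

\begin{Notation}\label{N_P}
Let $\widehat P_n$ be the compact metrizable space of sequences $x=(x_j)_{j\geq n}$ such that $x_n\in X_n$, $x_{j+1}\in X_{j+1}^+$, and $p_j(x_{j+1})=x_j$. The sequences which always use the first part of $X_{j+1}^+$ form the closed subset
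\[
P_n=X_n\times Q_n,\qquad\text{where}\qquad Q_n=\prod_{j\geq n}\CP^{N(j)}.
\]
Let $L_j$ be the pullback of $L$ under $x\mapsto x_{j+1}$, and set $\zeta_j=1-[L_j]\in K^0(\widehat P_n)$.

For $x\in\widehat P_n$, let $H_n(x)$ be the Hilbert space of $\pi_{x_n}$, and inductively set
\[
H_{j+1}(x)=H_j(x)\otimes\bigl(\C\oplus (L_j)_x^{\oplus s(j)}\bigr)\supset H_j(x).
\]
Thus $B(H_j(x))$ is the fiber of $\cC_j$ at $x_j$. Let $H(x)$ be the completion of the union of these spaces, and let $e_j$ be the projection onto $H_j(x)$. By Construction \ref{C_Gen}(\ref{C_Sc}), there is a representation $\Pi_x$ of $A$ on $H(x)$ such that $e_j$ commutes with $\Pi_x(S_j)$, and $S_j$ acts on $H_j(x)$ as $\pi_{x_j}$. Omitting initial terms of $x$ does not change $\Pi_x$. By equivariance, $\Pi_x\circ\gamma_g\cong\Pi_{g^{-1}x}$.
\end{Notation}

For $a\in A$, the map $x\mapsto e_j\Pi_x(a)e_j$ is a continuous section of $\cC_j$ over $\widehat P_n$. This is clear if $a$ comes from some $A_m$, and follows in general by uniform approximation. If $u$ intertwines $\Pi_x$ and $\Pi_y$, then $e_jue_j$ intertwines $\pi_{x_j}$ and $\pi_{y_j}$, and converges strongly to $u$. Hence the representations $\Pi_x$, for $x\in\widehat P_n$, are irreducible and pairwise inequivalent.

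The next lemma is our version of Villadsen's Euler class argument.

\begin{Lemma}\label{L_Euler}
For $j\geq n$ let $F_j\subset A$ be finite and selfadjoint. Let $B\subset\widehat P_n$ be compact. Suppose there is no $x\in B$ such that $e_j$ commutes with $\Pi_x(F_j)$ for all $j\geq n$. Then, for some $m$,
\[
\prod_{i=n}^m\zeta_i^{\,b(i)(|F_n|+\cdots+|F_i|)}=0\quad\text{in }K^0(B).
\]
\end{Lemma}

\begin{proof}
For $n\leq j\leq i$ and $a\in F_j$, the map $x\mapsto(e_{i+1}-e_i)\Pi_x(a)e_j$ is a continuous section of $V\otimes L_i$, where $V=(\cC_ie_j)^{\oplus s(i)}$. The vector bundle $V$ has rank at most $s(i)r(i)^2$, and is pulled back from a closed and open subset of $X_i$. By hypothesis these sections have no common zero in $B$. By compactness, the same is true of those with $i\leq m$, for some $m$. So the product of the corresponding K-theoretic Euler classes vanishes on $B$.

It remains to show that the Euler class $\chi=\sum_t(-1)^t[\Lambda^tV][L_i]^t$ of $V\otimes L_i$ divides $\zeta_i^{b(i)}$. Work over a component of $X_i$, on which $V$ has rank $k$. Then $\zeta_i^k-\chi$ is in the ideal generated by the rank zero classes on that component. Any product of $\dim X_i+1$ such classes is zero. So $(\zeta_i^k-\chi)^{\dim X_i+1}=0$, and $\chi$ divides $\zeta_i^{k(\dim X_i+1)}$.
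\end{proof}

\begin{Notation}\label{N_Sigma}
For the rest of this section, fix a homomorphism $\ph\colon A\to M_d(A)$, not necessarily unital, and fix $n\geq d$. We also write $\Pi_x$ and $e_j$ for their amplifications to $H(x)^d$. For $j\geq n$, say that $x$ is \emph{reduced at $j$} if $e_j$ commutes with $\Pi_x(\ph(S_j))$. Equivalently, $e_j$ commutes with $\Pi_x(F_j)$, where $F_j$ is the set of matrix entries of the elements of $\ph(\Sigma_j)$. We have $|F_j|\leq j^2|\Sigma_j|$.

If $x$ is reduced at $j$, let $\sigma_j(x)$ be the representation $\Pi_x\circ\ph$ of $S_j$ on $\Pi_x(\ph(1))H_j(x)^d$. Its dimension is at most $j\,r(j)$, so it is a direct sum of representations $\pi_y$ with $y\in X_j$. Let $\spec_j(x)$ be the set of $y$ which occur. Finally, let $\Omega^0$ be the closed set of all $x\in P_n$ which are reduced at every $j\geq n$.
\end{Notation}

If $x$ is reduced at $j$ and at $j+1$, then $\sigma_j(x)$ is a subrepresentation of $\sigma_{j+1}(x)|_{S_j}$. So Construction \ref{C_Gen}(\ref{C_Sc}) gives
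\begin{equation}\label{E_Descent}
\spec_j(x)\subset p_j\bigl(\spec_{j+1}(x)\cap X_{j+1}^+\bigr).
\end{equation}
Also, let $f\in C(X_j)$ be nonnegative, and choose $a\in S_j$ with $q_j(a)=f\cdot1$. Then, with $\max\varnothing=0$,
\begin{equation}\label{E_Cont}
\max\{f(y)\mid y\in\spec_j(x)\}=\|e_j\Pi_x(\ph(a))e_j\|.
\end{equation}
So the left hand side is continuous on the set of points which are reduced at $j$.

The following lemma is the central step.

\begin{Lemma}\label{L_Marker}
Let $l>n$, and let $K\subset X_l$ be a marker. Let $B\subset\Omega^0$ be a compact set such that $x_l\in K$ and $\spec_l(x)\not\subset K$ for all $x\in B$. Then $\prod_{i=l}^m\zeta_i^{c(i)}$ vanishes on $B$ for some $m$.
\end{Lemma}

\begin{proof}
Suppose not. Take $j>l$ satisfying (\ref{E_Marker}), and set $Z=\{x_j\mid x\in B\}\subset K_j$. The class $\prod_{i=l}^{j-1}\zeta_i^{c(i)}$ is nonzero in $K^0(Z)$, since its pullback to $B$ is nonzero. Consider the compact set
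\[
W=Z\times\CP^{N'(j)}\times Q_{j+1}\subset\widehat P_l.
\]
It consists of the sequences $w$ with $w_j\in Z$ which use the second part of $X_{j+1}^+$, and the first part at all other stages.

Enlarge $F_j$ by the matrix entries of the elements of $\ph(\Sigma_j')$, and keep the other sets $F_i$ for $i\geq l$. By Construction \ref{C_Gen}(\ref{C_Growth}), the resulting exponent of $\zeta_i$ in Lemma~\ref{L_Euler} is at most $c(i)$ for $i<j$, at most $N'(j)$ for $i=j$, and at most $c(i)\leq N(i)$ for $i>j$. No monomial with such exponents vanishes on $W$. Hence there is $w^{(j)}\in W$ which is reduced at every $i\geq l$, and such that $\sigma_j(w^{(j)})$ extends to a representation of $S_j'$ on the same space. Construction \ref{C_Gen}(\ref{C_Sb}) gives $\spec_j(w^{(j)})\subset K_j$. By (\ref{E_Descent}) and (\ref{E_Marker}), it follows that $\spec_l(w^{(j)})\subset K$.

Choose $x^{(j)}\in B$ whose terms in positions $l,\ldots,j$ agree with those of $w^{(j)}$. There are infinitely many choices for $j$, so along a subsequence $x^{(j)}$ converges to some $x\in B$. Then $w^{(j)}$ converges in $\widehat P_l$ to $(x_i)_{i\geq l}$. Applying (\ref{E_Cont}) at level $l$ to the function $\dist(\cdot,K)$, we get $\spec_l(x)\subset K$. This contradicts $x\in B$.
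\end{proof}

\begin{Prop}\label{P_Rigid}
The set
\[
\Omega_n(\ph)=\bigl\{x\in\Omega^0\mid \spec_j(x)\subset Gx_j\text{ for all }j\geq n\bigr\}
\]
is closed. For every compact set $B\subset P_n\setminus\Omega_n(\ph)$, there is $m$ such that $\prod_{i=n}^m\zeta_i^{(2\dim X_i+3)c(i)}$ vanishes on $B$.
\end{Prop}

\begin{proof}
For $x\in\Omega^0$ set $f_l(x)=\max\{\dist(y,Gx_l)\mid y\in\spec_l(x)\}$. This is continuous by (\ref{E_Cont}), since $\dist(\cdot,Gx_l)$ depends continuously on $x$ in the supremum norm. By (\ref{E_Descent}), the zero sets of the functions $f_l$ decrease. Their intersection is $\Omega_n(\ph)$, which is therefore closed. By compactness, there are $l>n$ and $\ep>0$ such that $f_l\geq\ep$ on $B\cap\Omega^0$.

By Construction \ref{C_Gen}(\ref{C_Mark}), the space $X_{l-1}\times\CP^{N(l-1)}$ is covered by the interiors of sets $K\cap K'$, in which $K$ and $K'$ are markers and $\dist(y,Gz)<\ep$ for all $y,z\in K\cap K'$. Refine this cover by $\dim X_l+1$ finite families of pairwise disjoint closed sets. Let $Z\subset K\cap K'$ be one of these sets. If $x\in B\cap\Omega^0$ and $x_l\in Z$, then $\spec_l(x)\not\subset K$ or $\spec_l(x)\not\subset K'$. Both conditions are open by (\ref{E_Cont}). So $\{x\in B\cap\Omega^0\mid x_l\in Z\}$ is a union of two compact sets as in Lemma~\ref{L_Marker}.

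For large $m$, the square of $\xi=\prod_{i=l}^m\zeta_i^{c(i)}$ thus vanishes on each of these unions. It then vanishes on their disjoint union, as $Z$ runs through one family. So $\xi^{2\dim X_l+2}$ vanishes on $B\cap\Omega^0$, and hence on a closed neighborhood of this set in $B$. The closure of the rest of $B$ is disjoint from $\Omega^0$, so $\prod_{i=n}^m\zeta_i^{c(i)}$ vanishes there for large $m$, by Lemma~\ref{L_Euler}. Multiply these two classes, and use $\dim X_l\leq\dim X_i$ for $i\geq l$.
\end{proof}

\begin{Lemma}\label{L_Inter}
Let $x\in\Omega^0$, let $y\in P_n$, and let $c$ be an integer such that $\sigma_j(x)\cong\pi_{y_j}^{\oplus c}$ for all $j\geq n$. Then every intertwiner from $\Pi_y$ to $\Pi_x\circ\ph$ maps $H_j(y)$ into $H_j(x)^d$ for all $j\geq n$. Restriction to $H_n(y)$ is a bijection from these intertwiners to the $c$-dimensional space of intertwiners from $\pi_{y_n}$ to $\sigma_n(x)$.
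\end{Lemma}

\begin{proof}
Let $V_j$ be the space of intertwiners from $\pi_{y_j}$ to $\sigma_j(x)$. The small subrepresentations of $\sigma_{j+1}(x)|_{S_j}$ span a copy of $\pi_{y_j}^{\oplus c}$. This copy contains $\sigma_j(x)$, and so equals it. Therefore restriction maps $V_{j+1}$ to $V_j$. Since elements of $V_{j+1}$ are multiples of isometries, restriction is isometric, and hence bijective. Thus $V_n$ extends to a $c$-dimensional space $V$ of intertwiners from $\Pi_y$ to $\Pi_x\circ\ph$ with the stated property. If $u$ is any intertwiner, then $e_jue_j\in V_j$ extends to some $u_j\in V$, and $u_j\to u$ strongly. So $u\in V$.
\end{proof}

\section{Large sets}\label{S_Large}

We now measure the size of the sets in Proposition~\ref{P_Rigid}, in the spirit of the cohomological index of \cite{FH}. The ring $K^0(Q_n)$ has a basis consisting of the monomials $\zeta^a=\prod_i\zeta_i^{a_i}$ with $0\leq a_i\leq N(i)$ and $a_i=0$ for all but finitely many $i$. Define the \emph{weight} of $\zeta^a$ to be $\sum_ia_i/N(i)$. Let $\fa$ be the ideal spanned by the monomials of weight at least $\frac12$.

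Throughout this section, $T$ is a $G$-invariant connected component of $X_n$. If $U\subset T\times Q_n$ is open and $\eta\in K^0(U)=K_0(C_0(U))$, we let $\overline\eta\in K^0(Q_n)$ be the class obtained by mapping $\eta$ to $K^0(T\times Q_n)$ and restricting to $\{t\}\times Q_n$. It does not depend on $t\in T$.

\begin{Def}\label{D_Large}
A closed set $\Omega\subset T\times Q_n$ is \emph{large} if for every open set $U\supset\Omega$ there is $\eta\in K^0(U)$ such that $\overline\eta$ is congruent mod $\fa$ to a monomial of weight at most $\frac1{16}$.
\end{Def}

Translates of large sets by elements of $G$ are large. The monomial in Proposition~\ref{P_Rigid} has weight at most $\sum_{i\geq1}2^{-i-4}=\frac1{16}$, and a class which vanishes on the complement of $U$ comes from $K^0(U)$. So
\begin{equation}\label{E_IsLarge}
\Omega_n(\ph)\cap(T\times Q_n)\text{ is large whenever }\ph\colon A\to M_d(A)\text{ and }n\geq d.
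\end{equation}

\begin{Lemma}\label{L_Large}
Large subsets of $T\times Q_n$ have the following properties.
\begin{enumerate}
\item\label{L_Large_3}
Any three large sets have a common point.
\item\label{L_Large_Part}
If a large set is the disjoint union of finitely many closed sets, then exactly one of them is large.
\item\label{L_Large_Inj}
If $\Omega$ is large, then $K_*(\Gamma(\cC_n|_T))\to K_*(\Gamma(\cC_n|_\Omega))$ is injective.
\end{enumerate}
\end{Lemma}

\begin{proof}
If (\ref{L_Large_3}) fails, the three sets have open neighborhoods with empty intersection. The product of the corresponding classes $\overline\eta$ is then zero. But it is congruent mod $\fa$ to a monomial of weight at most $\frac3{16}$.

For (\ref{L_Large_Part}), uniqueness follows from (\ref{L_Large_3}), and for existence it suffices to consider two sets. Suppose neither is large. Choose open neighborhoods $U_1$ and $U_2$ for which Definition~\ref{D_Large} fails. It then fails for smaller neighborhoods, so we may take $U_1\cap U_2=\varnothing$. There are $\eta_i\in K^0(U_i)$ such that $\overline\eta_1+\overline\eta_2$ is congruent to a monomial of weight at most $\frac1{16}$, and we have $\overline\eta_1\overline\eta_2=0$. Let $w_i$ be the least weight of a monomial occurring in $\overline\eta_i$, with $w_i=\infty$ if $\overline\eta_i=0$. We may assume $w_1\leq\frac1{16}$. The ring $K^0(Q_n)$ is the quotient of a polynomial ring over $\Z$ by monomials of weight greater than~$1$. Multiplying the parts of least weight, we conclude that $w_1+w_2>1$. So $\overline\eta_2\in\fa$, and $\eta_1$ contradicts the choice of $U_1$.

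For (\ref{L_Large_Inj}), let $\xi$ be in the kernel. Then $\xi$ vanishes on the closure of some open set $U\supset\Omega$. With $\eta$ as in Definition~\ref{D_Large}, we get $\eta\xi=0$ in $K_*(\Gamma(\cC_n|_T))\otimes K^0(Q_n)$. Write the image of $\eta$ in $K^0(T\times Q_n)$ as $\sum_a\eta_a\zeta^a$, with $\eta_a\in K^0(T)$. Then $\eta_a\xi=0$ for all $a$. One of the classes $\eta_a$ has rank one, and is thus invertible. So $\xi=0$.
\end{proof}

The following algebras play the role of division algebras.

\begin{Lemma}\label{L_Dp}
For every $p\geq2$ there is a bundle of $p\times p$ matrices over a connected finite CW complex, with section algebra $D_p$, such that the unital map $\C\to D_p$ is a KK-equivalence.
\end{Lemma}

\begin{proof}
Let $E=L\oplus\C^{p-1}$ over $S^2=\CP^1$, and let $w\colon S^2\to S^2$ have degree $p$. The bundles $w^*E$ and $L\otimes\C^p$ have the same rank and first Chern class, so are isomorphic. An isomorphism trivializes $w^*\End(E)$, and so extends $\End(E)$ to a matrix bundle over the space obtained by attaching a $3$-cell to $S^2$ along $w$. Its section algebra is an extension
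\[
0\longrightarrow C_0(\mathbb R^3,M_p)\longrightarrow D_p\longrightarrow\Gamma(\End(E))\longrightarrow0.
\]
The ideal has trivial $K_0$, and the quotient has trivial $K_1$. Identify the $K_0$-group of the quotient with $K^0(S^2)$, so that $[1]=[E]$, and normalize degrees by $\deg(L)=1$. Up to sign, the boundary map to $K_1(C_0(\mathbb R^3,M_p))\cong\Z$ is
\[
[V]\mapsto\deg(w^*V\otimes L^{-1})=p\deg(V)-\operatorname{rank}(V).
\]
This map is surjective, and its kernel is generated by $[E]$. So $K_0(D_p)=\Z[1]$ and $K_1(D_p)=0$. Now apply the Universal Coefficient Theorem.
\end{proof}

\begin{Prop}\label{P_Scalar}
Suppose that $\Gamma(\cC_n|_T)\cong C(X)\otimes D_p^{\otimes k}$ for some space $X$ and some $p$ and $k$. Let $\Omega\subset T\times Q_n$ be large. Then every normal element of $\Gamma(\cC_n|_\Omega)$ with countable spectrum is a scalar at some point of $\Omega$.
\end{Prop}

\begin{proof}
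Set $r=p^k$. Suppose $v$ is a counterexample. The algebra $C^*(1,v)$ is generated by its projections. So each point of $\Omega$ has a relatively closed and open neighborhood on which some projection has constant rank different from $0$ and $r$. By compactness and Lemma \ref{L_Large}(\ref{L_Large_Part}), we may assume that there is a projection $e\in\Gamma(\cC_n|_\Omega)$ of constant rank $h$, with $0<h<r$. We show that $r$ divides $h$, a contradiction.

Extend $e$ to a projection of rank $h$ over the closure of an open set $U\supset\Omega$. Choose $\eta\in K^0(U)$ with $\overline\eta\in\zeta^a+\fa$, where $\zeta^a$ has weight at most $\frac1{16}$. The product $\eta^2[e]$ is supported in $U$, so it defines a class in $K_0(C(X\times Q_n)\otimes D_p^{\otimes k})$. By Lemma~\ref{L_Dp}, every such class is the product of $[1]$ and an element of $K^0(X\times Q_n)$. Now restrict everything to a slice $\{t\}\times Q_n$, keeping the same names. There the matrix bundle is trivial, $[1]$ becomes $r$, and $[e]$ becomes the class of a vector bundle of rank $h$. So
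\[
\overline{\eta^2[e]}\in rK^0(Q_n).
\]
The coefficient of $\zeta^{2a}$ in $\overline\eta^{\,2}$ is $1$. It therefore suffices to show that its coefficient in $\xi=\overline{\eta^2([e]-h)}$ is zero.

We use the Chern character, with values in rational \v Cech cohomology with compact supports. It sends $\zeta_i$ to an invertible multiple of $z_i=c_1(L_i)$. So it identifies each ideal of $K^0(Q_n)\otimes\Q$ generated by monomials in the $\zeta_i$ with the ideal generated by the same monomials in the $z_i$. Let $\fa'$ be the homogeneous ideal corresponding to $\fa$, and set $|a|=\sum_i a_i$. Write $\operatorname{ch}(\eta)=\sum_i\eta_i$ with $\eta_i\in H_c^{2i}(U;\Q)$. For $i<|a|$, the image $\overline\eta_i$ of $\eta_i$ in $H^*(Q_n;\Q)$ lies in $\fa'$. Write $\operatorname{ch}([e]-h)=\sum_{l\geq1}\theta_l$, with $\theta_l$ of degree $2l$. Then
\[
\operatorname{ch}(\xi)=\sum_{i,j\geq0}\ \sum_{l\geq1}\overline{\eta_i\eta_j\theta_l}.
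\]
If $i+j+l\leq2|a|$, then one of $i$ and $j$, say $i$, is less than $|a|$. That term is $\overline\eta_i\cdot\overline{\eta_j\theta_l}\in\fa'$. Thus $\xi$ is a combination of monomials which have weight at least $\frac12$ or total degree greater than $2|a|$. The monomial $\zeta^{2a}$ is not among these.
\end{proof}

We can now attach an element of $G$ to every automorphism of $A$.

\begin{Prop}\label{P_Omega}
There is a homomorphism $\omega_T\colon\Aut(A)\to G$ which is trivial on inner automorphisms and satisfies $\omega_T(\gamma_g)=g$ for $g\in G$, and which has the following property. If $\omega_T(\alpha)=1$, then there are a large set $\Omega\subset T\times Q_n$ and a $C(\Omega)$-linear automorphism $\beta=(\beta_x)_{x\in\Omega}$ of $\Gamma(\cC_n|_\Omega)$ such that
\begin{equation}\label{E_Beta}
\beta_x\bigl(e_n\Pi_x(a)e_n\bigr)=e_n\Pi_x(\alpha(a))e_n\qquad\text{for }a\in A\text{ and }x\in\Omega.
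\end{equation}
\end{Prop}

\begin{proof}
Take $\ph=\alpha$ and $d=1$. For $x\in\Omega_n(\alpha)$, a dimension count shows that $\sigma_j(x)\cong\pi_{g^{-1}x_j}$ for some $g\in G$. By freeness and (\ref{E_Descent}), the element $g$ is unique and independent of $j$. This partitions $\Omega_n(\alpha)\cap(T\times Q_n)$ into sets $\Omega(\alpha,g)$, which are closed by (\ref{E_Cont}). By (\ref{E_IsLarge}) and Lemma \ref{L_Large}(\ref{L_Large_Part}), there is exactly one $g$ such that $\Omega(\alpha,g)$ is large. Call it $\omega_T(\alpha)$.

For $x\in\Omega(\alpha,g)$, Lemma~\ref{L_Inter} provides an isometric intertwiner $u$ from $\Pi_{g^{-1}x}$ to $\Pi_x\circ\alpha$. It maps $H_j(g^{-1}x)$ into, and hence onto, $H_j(x)$ for all $j\geq n$. So $u$ is unitary. Since the representations $\Pi_y$ are pairwise inequivalent, we get the stated values on inner automorphisms and on $\gamma_g$.

Let $g=\omega_T(\alpha)$, $h=\omega_T(\alpha')$, and $k=\omega_T(\alpha\circ\alpha')$. By Lemma \ref{L_Large}(\ref{L_Large_3}), there is
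\[
x\in\Omega(\alpha,g)\cap g\,\Omega(\alpha',h)\cap\Omega(\alpha\circ\alpha',k).
\]
Then $\Pi_{k^{-1}x}\cong\Pi_x\circ\alpha\circ\alpha'\cong\Pi_{g^{-1}x}\circ\alpha'\cong\Pi_{h^{-1}g^{-1}x}$. So $k=gh$.

If $\omega_T(\alpha)=1$, take $\Omega=\Omega(\alpha,1)$, and let $\beta_x$ be conjugation by $u|_{H_n(x)}$. Then (\ref{E_Beta}) holds. Taking $a\in A_n$ there shows that $\beta_x$ depends continuously on $x$.
\end{proof}

\begin{Lemma}\label{L_K}
Let $\alpha\in\Aut(A)$, and let $\eta,\eta'\in K_*(A_1)$ satisfy $\alpha_*(\eta)=\eta'$ in $K_*(A)$. Then for all sufficiently large $n$ and every invariant component $T$ of $X_n$, the classes $(\gamma_{\omega_T(\alpha)})_*(\eta)$ and $\eta'$ have the same image in $K_*(\Gamma(\cC_n|_T))\otimes\Q$.
\end{Lemma}

\begin{proof}
We may treat each of the finitely many possible values $g$ of $\omega_T(\alpha)$ separately. Replacing $\alpha$ by $\alpha\circ\gamma_g^{-1}$ and $\eta$ by $(\gamma_g)_*(\eta)$, we need only consider $T$ with $\omega_T(\alpha)=1$.

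Represent $\eta$ by a unitary or a difference of projections in matrices over $A_1$. Approximate their images under $\alpha$ to within $\frac12$ by elements of the same kind over some $A_m$. For all large $n$, the approximants represent $\eta'$ in $K_*(A_n)$. With $\Omega$ and $\beta$ as in Proposition~\ref{P_Omega}, equation (\ref{E_Beta}) then gives $\beta_*(\eta)=\eta'$ in $K_*(\Gamma(\cC_n|_\Omega))$.

The map $\beta_*$ is multiplication by the class of a line bundle, namely (up to duality) the bundle $\lambda$ spanned by the unitaries which implement the automorphisms $\beta_x$. If $r$ is the matrix size over $T$, the determinant trivializes $\lambda^{\otimes r}$. Since $[\lambda]-1$ is nilpotent, it follows that $[\lambda]=1$ in $K^0(\Omega)\otimes\Q$. So $\beta_*$ is rationally the identity, and Lemma \ref{L_Large}(\ref{L_Large_Inj}) finishes the proof.
\end{proof}

\section{The direct systems}\label{S_Systems}

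In this section, $X$ is a connected finite CW complex with a free action of $G$. The group acts on algebras of the form $C(X)\otimes B$ through the first factor.

For unital nuclear $C^*$-algebras $C$ and $J$, their \emph{join} is
\[
C\star J=\bigl\{f\in C([0,1],\,C\otimes J)\mid f(0)\in C\otimes1\text{ and }f(1)\in1\otimes J\bigr\}.
\]
It is functorial for unital homomorphisms. It is finitely generated if $C$ and $J$ are: use $1$, $t$, $(1-t)c$, and $tj$, for generators $c$ of $C$ and $j$ of $J$. Pointwise tensor product defines a unital homomorphism
\begin{equation}\label{E_Mult}
(C\star J)\otimes(C'\star J')\longrightarrow(C\otimes C')\star(J\otimes J').
\end{equation}
The kernel of $\ev_1\colon C\star J\to J$ is the mapping cone of $C\to C\otimes J$. So if $\C\to J$ is a KK-equivalence, then so is $\C\to C\star J$.

Set $I_s=\C\star M_s$, the unitized cone over $M_s$, and let $\tau_1$ be its tracial state $\tr\circ\ev_1$. If $\tau$ is a tracial state on $B$, say that a unital homomorphism $\chi\colon B\to B'$ is \emph{$(\tau,\ep)$-concentrated} if $\sigma\circ\chi\geq(1-\ep)\tau$ for all tracial states $\sigma$ on $B'$. When $B'$ is subhomogeneous, it is enough to check this on the normalized traces of irreducible representations.

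Our building blocks will have no nontrivial projections, so we cannot obtain simplicity by adding point evaluations as direct summands. As in the construction of $\cZ$ in \cite{JS}, we reach them through homotopies instead. The next two lemmas do this.

\begin{Lemma}\label{L_Spread}
Let $B$ be $C(X)$ or $C(X)\otimes(C\star J)$, in which $C$ and $J$ are section algebras of matrix bundles over finite CW complexes $Y$ and $Y'$, with $Y'$ connected. Let $\rho$ be a finite dimensional unital representation of $B$ such that $\tr\circ\rho$ is $G$-invariant, and let $\ep>0$. Then there are arbitrarily large $s$ and unital equivariant homomorphisms $\psi\colon B\to B\otimes I_s$ such that $(\id\otimes\ev_0)\circ\psi=\id_B$ and $(\id\otimes\ev_1)\circ\psi$ is $(\tr\circ\rho,\ep)$-concentrated.
\end{Lemma}

\begin{proof}
We treat the second case; the first is the same but easier. The spectrum $Z$ of $B$ is the product of $X$ and the topological join of $Y$ and $Y'$. For $z\in Z$ let $\pi_z$ be the corresponding irreducible representation, and for closed $V\subset Z$ let $B_V$ be the corresponding quotient of $B$.

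Each $z$ has a closed neighborhood $V$, with disjoint translates, such that the quotient map $B\to B_V$ is homotopic to a unital homomorphism which factors through $\pi_z$. If the join coordinate $t$ of $z$ is in $(0,1)$, this follows from local triviality and local contractibility. If $t=0$, take $V$ to be given by the conditions that $t\leq\frac12$ and that the coordinates in $X\times Y$ lie in a small neighborhood of $z$. First contract $t$ to $0$, and then use local triviality and local contractibility over $X\times Y$. The case $t=1$ is similar.

Fix an irreducible representation $\pi_*$ at $t=1$, and let $R$ be its dimension. By moving $t$ to $1$, and using connectedness of $X\times Y'$ and of unitary groups, we see that for every finite dimensional unital representation $\pi$, the representations $\pi\otimes1_R$ and $\pi_*\otimes1_{\dim\pi}$ are homotopic. With $s_0=R\dim\rho$, it follows that $\pi_z\otimes1_{s_0}$ is homotopic to a multiple of $\rho$. Combine this with the previous paragraph, and extend equivariantly to $GV$. We get a homotopy of unital equivariant homomorphisms
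\[
h_u\colon B\to B_{GV}\otimes M_{s_0},\qquad u\in[0,1],
\]
such that $h_0(a)=a|_{GV}\otimes1$ and every fiber of $h_1$ has normalized trace $\tr\circ\rho$.

Take $k>\dim Z$ with $k\ep>\dim Z$. Apply Ostrand's theorem to the cover of $Z/G$ given by the interiors of the sets $GV$. Consider one of the $k$ families, regarded as a family of invariant subsets of $Z$. For each member, choose an invariant continuous function $\lambda\colon Z\to[0,1]$ which is $1$ on it and is supported in the interior of an associated set $GV$, in such a way that the supports are disjoint. For $a\in B$, the formula $(z,u)\mapsto h_{u\lambda(z)}(a)(z)$ on these supports, and $(z,u)\mapsto a(z)\otimes1$ elsewhere, defines an element of $B\otimes I_{s_0}$. This gives a unital equivariant homomorphism $B\to B\otimes I_{s_0}$.

Let $s=ks_0$, and let $\psi$ be the block diagonal sum of these $k$ homomorphisms. At $u=1$ and any $z\in Z$, at least $k-\dim Z$ of the blocks have normalized trace $\tr\circ\rho$.
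\end{proof}

\begin{Lemma}\label{L_Cone}
Let $s,p\geq2$ and let $\ep\in(0,1)$.
\begin{enumerate}
\item\label{L_Cone_D}
For all large $k$ there is a $(\tau_1,\ep)$-concentrated homomorphism $I_s\to D_p^{\otimes k}$.
\item\label{L_Cone_Mu}
There is a unital homomorphism $\mu\colon I_s\to I_s\star I_s$ such that $\mu(f)(0)=f\otimes1$ and $(\tau_1\otimes\tau_1)(\mu(f)(t))=\tau_1(f)$ for all $f\in I_s$ and $t\in[0,1]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (\ref{L_Cone_D}), identify tracial states on $I_s$ with probability measures on $[0,1]$. The infinite tensor power of a separable unital subhomogeneous algebra without characters is $\cZ$-stable, by \cite[Theorem 1.1]{DT}. So $\cZ$ embeds unitally in $D_p^{\otimes\infty}$. By \cite[Theorem 2.1]{Ro}, the prime dimension drop algebra $M_{s+1}\star M_s\supset I_s$ has a unital embedding in $\cZ$ under which the trace of $\cZ$ corresponds to Lebesgue measure. We get a map $I_s\to D_p^{\otimes\infty}$ under which every tracial state corresponds to Lebesgue measure.

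The cone over $M_s$ is projective \cite{Lo}, so this map is a pointwise limit of unital homomorphisms to the algebras $D_p^{\otimes k}$. All tracial states on $D_p^{\otimes k}$ extend to $D_p^{\otimes\infty}$. Hence for large $k$ there is a unital homomorphism $I_s\to D_p^{\otimes k}$ under which every tracial state assigns mass at least $1-\ep$ to $[\ep/2,1]$. Precompose it with the endomorphism of $I_s$ induced by $u\mapsto\min(2u/\ep,1)$.

For (\ref{L_Cone_Mu}), regard elements of $I_s\otimes I_s$ as functions of $(u_1,u_2)\in[0,1]^2$. Let $(w_t)_{t\in[0,1]}$ be a unitary path in $M_s\otimes M_s$ from $1$ to the flip. Concatenate the three paths of homomorphisms $I_s\to I_s\otimes I_s$ which send $f$ to
\[
f\bigl(u_1(1-t+tu_2)\bigr)\otimes1,\qquad
w_t\bigl(f(u_1u_2)\otimes1\bigr)w_t^*,\qquad
1\otimes f\bigl(u_2(t+(1-t)u_1)\bigr).
\]
The result runs from $f\otimes1$ to $1\otimes f$, and its value at $(1,1)$ is always unitarily equivalent to $f(1)\otimes1$.
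\end{proof}

\begin{Prop}\label{P_ASH}
There is a system as in Construction~\ref{C_Gen} with the following properties.
\begin{enumerate}
\item\label{P_ASH_Form}
$A_n=C(X)\otimes B_n$ with $B_n$ subhomogeneous, $X_n=X\times Y_n$, and $q_n$ is the tensor product of $\id_{C(X)}$ and a map from $B_n$ onto the section algebra $C_n$ of a matrix bundle over $Y_n$. Each connecting map is homotopic to the tensor product of $\id_{C(X)}$ and a unital map $B_n\to B_{n+1}$.
\item\label{P_ASH_Simple}
$A$ is simple and infinite dimensional, and has a unique tracial state.
\item\label{P_ASH_KK}
The unital map $\C\to B_n$ is a KK-equivalence for every $n$.
\item\label{P_ASH_D}
For every $n$ there is $k(n)$ such that each of $D_2^{\otimes k(n)}$ and $D_3^{\otimes k(n)}$ is a direct summand of $C_n$.
\end{enumerate}
\end{Prop}

\begin{proof}
We take $B_n=C_n\star J_n$ with $J_n=D_2^{\otimes k(n)}$, and we let $q_n$ be evaluation at $t=0$. This gives (\ref{P_ASH_KK}). Start with $C_1=\C$ and $k(1)=0$.

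We first explain how the sets $K_n$ are chosen. Suppose $X_l$ has been constructed, with $l\geq2$. Choose a countable family of closed balls $V\subset\CP^{N(l-1)}$ whose interiors form a base for the topology. Take them so small that for each $V$ there is a path $(u_t)_{t\in[0,1]}$ in the unitary group of $\C^{N(l-1)+1}$ with $u_0=1$ and $u_1V\cap V=\varnothing$. Choose a countable set of invariant continuous functions $f\colon X_{l-1}\to[0,1]$, containing $0$, such that for every orbit and every neighborhood $U$ of it, one of these functions is $0$ near the orbit and $1$ off $U$. Set
\[
K(V,f)=\bigl\{(x,u_{f(x)}y)\mid x\in X_{l-1}\text{ and }y\in V\bigr\}.
\]
If $f=0$ near $x$ and $f=1$ off $U$, and $y$ is interior to $V$, then $K(V,0)\cap K(V,f)$ is a neighborhood of $(x,y)$ contained in $U\times V$. So Construction \ref{C_Gen}(\ref{C_Mark}) holds if all the sets $K(V,f)$ are markers. To achieve this, fix in advance a sequence of pairs $(l_n,i_n)$ for $n\geq2$, with $2\leq l_n\leq n$, in which every pair $(l,i)$ with $l\geq 2$ and $i\geq 1$ occurs infinitely often. Define $K_n$ by (\ref{E_Marker}), using the $i_n$-th set $K(V,f)$ at level $l_n$. Take $K_1=\varnothing$.

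The map $(x,y)\mapsto(x,u_{f(x)}y)$, together with the action of the unitary group on $L$, gives an equivariant $C(X)$-linear identification $\Gamma(\cC_n|_{K_n})=C(X)\otimes C_n'$. Here $C_n'$ is the restriction of $C_n$ to $Y_{l-1}\times V\times\prod_{i=l}^{n-1}\CP^{N(i)}$, with $l=l_n$. Replacing $f$ by $tf$ for $t\in[0,1]$, we see that the restriction map
\begin{equation}\label{E_Res}
C(X)\otimes C_n\longrightarrow\Gamma(\cC_n|_{K_n})=C(X)\otimes C_n'
\end{equation}
is homotopic to the tensor product of $\id_{C(X)}$ and the quotient map $C_n\to C_n'$.

Now suppose $A_1,\ldots,A_n$ are given, each with a chosen dense sequence. Set $\ep=1/(n+1)$. Choose a finite dimensional unital representation $\rho_n$ of $A_n$, with $\tr\circ\rho_n$ invariant, such that $\|\rho_n(a)\|\geq\frac12\|a\|$ whenever $a$ is the image in $A_n$ of one of the first $n$ terms of one of these sequences. Apply Lemma~\ref{L_Spread}, getting $\psi\colon A_n\to A_n\otimes I_s$ with $s=s(n)>n\,r(n)$. By Lemma~\ref{L_Cone}, choose $k$ with $2^k>n\,r(n)$ and $(\tau_1,\ep)$-concentrated maps $\theta_p\colon I_s\to D_p^{\otimes k}$ for $p=2,3$. Set $k(n+1)=k(n)+k$, and
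\[
\Lambda=\C\oplus M_s\oplus D_2^{\otimes k}\oplus D_3^{\otimes k},\qquad
\theta_\Lambda=(\ev_0,\ev_1,\theta_2,\theta_3)\colon I_s\to\Lambda.
\]
With $\mu$ as in Lemma~\ref{L_Cone}, set $\theta=(\theta_\Lambda\star\theta_2)\circ\mu\colon I_s\to\Lambda\star D_2^{\otimes k}$. Define
\[
S_n=C(X)\otimes\bigl((C_n\otimes\Lambda)\star J_{n+1}\bigr),
\]
and let $A_n\to S_n$ be $(\id\otimes\theta)\circ\psi$ followed by (\ref{E_Mult}). Evaluation at $t=0$, followed by projection to the summand $\C$ of $\Lambda$, extends $q_n$ to $S_n$.

Let $W(N)$ be the section algebra of $\End(\C\oplus L^{\oplus s})$ over $\CP^N$. It contains $\C\oplus M_s$ as a unital block diagonal subalgebra. Define
\[
C_{n+1}=\bigl(C_n\otimes(D_2^{\otimes k}\oplus D_3^{\otimes k})\bigr)\oplus\bigl(C_n\otimes W(N(n))\bigr)\oplus\bigl(C_n'\otimes W(N'(n))\bigr).
\]
There is a unital equivariant $C(X)$-linear map $C(X)\otimes C_n\otimes\Lambda\to C(X)\otimes C_{n+1}$. Its first component comes from the last two summands of $\Lambda$. Its second comes from $\C\oplus M_s\subset W(N(n))$. Its third comes from (\ref{E_Res}) and $\C\oplus M_s\subset W(N'(n))$. Taking joins with $J_{n+1}$ over each point of $X$, we get $S_n\to A_{n+1}$. This map has range in the subalgebra $S_n'\subset A_{n+1}$ obtained by replacing $W(N'(n))$ with $\C\oplus M_s$.

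The order of the choices matters. The algebra $S_n$ is finitely generated and does not depend on $N(n)$ or $N'(n)$. So we can choose $\Sigma_n$, and then $N(n)$ as in Construction \ref{C_Gen}(\ref{C_Growth}). The algebra $S_n'$ is finitely generated and does not depend on $N'(n)$. So we can next choose $\Sigma_n'$, and finally $N'(n)$.

We check Construction \ref{C_Gen}(\ref{C_S}). Every irreducible representation of $S_n$ or $S_n'$ at a parameter $t>0$ has dimension at least $2^k$. At $t=0$, they all have dimension at least $\min(s,2^k)$, except for those of $C(X)\otimes C_n\otimes\C$ in the case of $S_n$, and those of $C(X)\otimes C_n'\otimes\C$ in the case of $S_n'$. This gives (\ref{C_Sa}) and (\ref{C_Sb}). For $y\in X_{n+1}^+$, the restriction of $\pi_y$ to $S_n$ is the sum of $\pi_{p_n(y)}$ and an irreducible representation of dimension at least $s$. For other $y$, it is irreducible of dimension at least $2^k$. This gives (\ref{C_Sc}). So we have a system as in Construction~\ref{C_Gen}.

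Part (\ref{P_ASH_D}) holds by induction. Part (\ref{P_ASH_Form}) follows from the homotopy for (\ref{E_Res}) and the fact that $\psi$ is homotopic to $a\mapsto a\otimes1$.

It remains to prove (\ref{P_ASH_Simple}). Let $\sigma$ be the normalized trace of an irreducible representation of $A_{n+1}$. Its pullback to $A_n\otimes(\Lambda\star D_2^{\otimes k})$ is the product of a tracial state on $A_n$ and one of the form $f\mapsto(\lambda_1\otimes\lambda_2)(f(t))$. Here $\lambda_2$ is a tracial state on $D_2^{\otimes k}$, and $\lambda_1$ is a tracial state on $\Lambda$ which either is supported on a summand $D_p^{\otimes k}$ or assigns mass $s/(s+1)\geq1-\ep$ to $M_s$. So $\lambda_1\circ\theta_\Lambda$ and $\lambda_2\circ\theta_2$ both dominate $(1-\ep)\tau_1$. By the properties of $\mu$ and $\psi$, we get
\begin{equation}\label{E_Conc}
\sigma|_{A_n}\geq\Bigl(\frac n{n+1}\Bigr)^3\tr\circ\rho_n.
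\end{equation}
The same then holds for every tracial state on $A_{n+1}$. So the restrictions to $A_n$ of any two tracial states on $A$ differ in norm by at most $6/(n+1)$. Since $A$ has a tracial state, it has exactly one.

A nonzero ideal of $A$ contains the nonzero image of a positive element $a$ of some $A_m$. By the choice of the representations, $\rho_n(a)\neq0$ for large $n$. By (\ref{E_Conc}), no irreducible representation of $A_{n+1}$ annihilates $a$. So $a$ is full, and $A$ is simple. Finally, $A$ has the infinite dimensional irreducible representations $\Pi_x$.
\end{proof}

Omitting the joins and the algebras $D_p$ gives an AH version.

\begin{Prop}\label{P_AH}
There is a system as in Construction~\ref{C_Gen} which satisfies parts (\ref{P_ASH_Form}) and (\ref{P_ASH_Simple}) of Proposition~\ref{P_ASH}, and whose limit is an AH algebra.
\end{Prop}

\begin{proof}
Take $B_n=C_n$, $q_n=\id$, and $C_1=\C$. Choose $K_n$ and $\ep$ as before. Choose $\rho_n$ as before and of the form $\rho'\otimes\rho''$, where $\rho'$ is evaluation on a finite invariant subset of $X$ and $\rho''\colon C_n\to M_R$. Lemma~\ref{L_Spread} provides an equivariant $(\tr\circ\rho',\ep)$-concentrated map $\psi'\colon C(X)\to C(X)\otimes M_{s'}$, homotopic to $f\mapsto f\otimes1$, with $s'>n\,r(n)$. Set $s=s(n)=s'R$, and
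\[
\psi=\psi'\otimes\rho''\colon A_n\to C(X)\otimes M_s\subset A_n\otimes M_s.
\]
Let $S_n=A_n\otimes(\C\oplus M_s)$, with the map $a\mapsto(a,\psi(a))$ from $A_n$. Define
\[
C_{n+1}=\bigl(C_n\otimes W(N(n))\bigr)\oplus\bigl(C_n'\otimes W(N'(n))\bigr),
\]
and define $S_n\to S_n'\to A_{n+1}$, $N(n)$, and $N'(n)$ as before. The verification of Construction~\ref{C_Gen} is the same as the one at $t=0$ above, and part (\ref{P_ASH_Form}) follows from the homotopies for $\psi'$ and (\ref{E_Res}). In every irreducible representation of $A_{n+1}$, the summand $M_s$ has relative rank $s/(s+1)$. So (\ref{E_Conc}) holds, and part (\ref{P_ASH_Simple}) follows. By induction, each $\cC_n$ is the endomorphism bundle of a vector bundle, so $A$ is AH.
\end{proof}

\section{The main theorem}\label{S_Main}

We give $\Aut(A)$ the topology of pointwise norm convergence. The Elliott invariant, which includes the order on $K_0$, and its morphisms are as in \cite{HP}. Following \cite{Wa}, a unital subalgebra $B\subset A$ has \emph{finite index} if there are a conditional expectation $E\colon A\to B$ and $v_1,\ldots,v_d\in A$ such that
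\begin{equation}\label{E_Basis}
a=\sum_{i=1}^dv_iE(v_i^*a)\qquad\text{for all }a\in A.
\end{equation}

\begin{Thm}\label{T_Main}
There is an infinite dimensional simple separable unital ASH algebra $A$, with $\Ell(A)\cong\Ell(\cZ)$, which has the following properties.
\begin{enumerate}
\item
Every continuous action of a compact group on $A$ is trivial. In particular, $\Aut(A)$ is torsion free.
\item
The only unital subalgebra of $A$ of finite index is $A$ itself.
\end{enumerate}
\end{Thm}

The next two theorems come from the same construction with $G$ nontrivial, or with $X$ larger than a point.

\begin{Thm}\label{T_Prescribed}
Let $\kappa\colon G\to G'$ be a homomorphism of finite groups. Then there are an infinite dimensional simple separable unital ASH algebra $A$ with a unique tracial state, an embedding $G'\subset\Aut(\Ell(A))$, and homomorphisms
\[
G\overset{\gamma}{\longrightarrow}\Aut(A)\overset{\omega}{\longrightarrow}G
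\]
such that $\omega\circ\gamma=\id_G$ and $\alpha_*=\kappa(\omega(\alpha))$ for all $\alpha\in\Aut(A)$. If $\kappa$ is injective, then $\omega$ is injective on every compact subgroup of $\Aut(A)$.
\end{Thm}

\begin{Thm}\label{T_Blackadar}
There are a simple separable unital AH algebra $A$ with a unique tracial state and an automorphism $F$ of $\Ell(A)$ of order two such that $F$ is induced by an automorphism of $A$ of order four, but $\alpha^2$ is not inner for any $\alpha\in\Aut(A)$ with $\alpha_*=F$.
\end{Thm}

We prove two propositions first. In both, the system is the one from Proposition~\ref{P_ASH}, and $\tau$ is the tracial state of $A$. It is faithful, since $A$ is simple. All components of $X_n=X\times Y_n$ are invariant. For $p=2,3$, let $T_{n,p}$ be the component corresponding to $D_p^{\otimes k(n)}$. For every $a\in A$, uniformly in $x\in P_n$, we have
\begin{equation}\label{E_Asymp}
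\lim_{n\to\infty}\bigl\|[e_n,\Pi_x(a)]\bigr\|=0\qquad\text{and}\qquad
\lim_{n\to\infty}\tr\bigl(e_n\Pi_x(a)e_n\bigr)=\tau(a),
\end{equation}
where $\tr$ is the normalized trace of $B(H_n(x))$. Indeed, it suffices to consider $a\in A_m$. For $n\geq m$, the commutator is then zero, and the second expression is the value at $a$ of a tracial state on $A_n$. So the claim follows from uniqueness of $\tau$.

\begin{Prop}\label{P_Compact}
Let $\alpha$ belong to a compact subgroup of $\Aut(A)$. Suppose that $\omega_{T_{n,p}}(\alpha)=1$ for $p=2,3$ and all large $n$. Then $\alpha=\id_A$.
\end{Prop}

\begin{proof}
The closure of the group generated by $\alpha$ is compact, abelian, and metrizable. So $A$ is the closed linear span of eigenvectors of $\alpha$, with eigenvalues in a countable subgroup $\Delta$ of the circle. Suppose $\alpha(a)=\lambda a$ with $a\neq0$. We must show $\lambda=1$. By (\ref{E_Asymp}) and $\tau(a^*a)>0$, we can choose $n$ as in the hypothesis and such that $e_n\Pi_x(a)e_n\neq0$ for all $x\in P_n$.

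Let $p\in\{2,3\}$, and set $r=p^{k(n)}$. Take $\Omega\subset T_{n,p}\times Q_n$ and $\beta$ from Proposition~\ref{P_Omega}. By (\ref{E_Beta}), the algebra $B(H_n(x))$ is spanned by eigenvectors of $\beta_x$ with eigenvalues in $\Delta$. So all eigenvalues of $\beta_x$ are in $\Delta$. Also, $\lambda$ is one of them.

Write $\beta_x=\operatorname{Ad}(u)$, with $u$ a unitary of determinant~$1$. Then $u$ is unique up to an $r$-th root of unity, and locally can be chosen continuously. So $v(x)=u^r$ is a well defined unitary in $\Gamma(\cC_n|_\Omega)$. If $\mu_1,\ldots,\mu_r$ are the eigenvalues of $u$, then $\mu_i/\mu_j\in\Delta$ for all $i$ and $j$, so $\mu_i^r=\prod_j(\mu_i/\mu_j)\in\Delta$. Thus $v$ has countable spectrum. By Proposition~\ref{P_Scalar}, there is $x$ such that $v(x)$ is a scalar, that is, $\beta_x^r=\id$. Hence $\lambda^r=1$.

We have shown that the order of $\lambda$ divides both $2^{k(n)}$ and $3^{k(n)}$. So $\lambda=1$.
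\end{proof}

\begin{Prop}\label{P_Index}
If $G$ is trivial, then $A$ has no proper unital subalgebra of finite index.
\end{Prop}

\begin{proof}
Let $E\colon A\to B$ and $v_1,\ldots,v_d$ satisfy (\ref{E_Basis}). The elements $v_i-E(v_i)$, together with $1$, also satisfy (\ref{E_Basis}). So we may assume that $v_1=1$ and $E(v_i)=0$ for $i>1$. By (\ref{E_Basis}), the formula $\ph(a)=(E(v_i^*av_j))_{i,j}$ defines a homomorphism $\ph\colon A\to M_d(A)$. Set
\[
c=\sum_{i=1}^d\tau(E(v_i^*v_i))=1+\sum_{i=2}^d\tau(E(v_i^*v_i)).
\]
It suffices to prove that $c=1$. For then $E(v_i^*v_i)=0$ for $i>1$, so $E(v_i^*a)=0$ for all $a$ by the Cauchy-Schwarz inequality, and (\ref{E_Basis}) becomes $a=E(a)$.

Let $j\geq n\geq d$ and $x\in\Omega_n(\ph)$. Since $G$ is trivial, $\sigma_j(x)$ is a multiple of $\pi_{x_j}$. The multiplicity is $\sum_i\tr(e_j\Pi_x(E(v_i^*v_i))e_j)$, which converges uniformly to $c$ by (\ref{E_Asymp}). As $\Omega_n(\ph)\neq\varnothing$, the number $c$ is an integer. Fix $n$ so large that $\sigma_j(x)\cong\pi_{x_j}^{\oplus c}$ for all $j\geq n$ and $x\in\Omega_n(\ph)$, and also so large that $\|[e_n,\Pi_x(v_i)]\|\leq1/(2d)$ for all $i$ and all $x\in P_n$.

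Let $x\in\Omega_n(\ph)$. We claim that
\[
w\longmapsto u=\bigl(w\Pi_x(v_i^*)\bigr)_{i=1}^d
\]
is a linear bijection from the commutant $\Pi_x(B)'$ to the space of intertwiners from $\Pi_x$ to $\Pi_x\circ\ph$, with inverse $u\mapsto u_1$. (This is Frobenius reciprocity.) The adjoint of (\ref{E_Basis}) gives $\sum_jE(v_i^*av_j)v_j^*=v_i^*a$, so $u$ is an intertwiner, and clearly $u_1=w$. Conversely, let $u$ be an intertwiner. For $b\in B$ the first row of $\ph(b)$ is $(b,0,\ldots,0)$, so $u_1\in\Pi_x(B)'$. Moreover,
\[
u_1\Pi_x(v_i^*)=\sum_j\Pi_x(E(v_i^*v_j))u_j=\bigl(\Pi_x(\ph(1))u\bigr)_i=u_i.
\]
This proves the claim.

By Lemma~\ref{L_Inter}, the $C^*$-algebra $\Pi_x(B)'$ has dimension $c$ and leaves $H_n(x)$ invariant. It acts faithfully there. Indeed, if $we_n=0$, then, since $u$ is a multiple of an isometry,
\[
\|w\|\leq\|u\|=\|ue_n\|\leq\sum_{i=1}^d\bigl\|w[\Pi_x(v_i^*),e_n]\bigr\|\leq\tfrac12\|w\|.
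\]
We thus obtain a $c$-dimensional unital $C^*$-subalgebra $\mathcal A_x\subset B(H_n(x))$.

These subalgebras form a vector subbundle of $\cC_n$ over $\Omega_n(\ph)$. To see this, note that the intertwiners from $\pi_{x_n}$ to $\sigma_n(x)$ are the solutions in $B(H_n(x))^d$ of finitely many linear equations, indexed by $\Sigma_n$, which depend continuously on $x$. The solution spaces have constant dimension $c$, so they form a vector bundle. The first coordinate map is injective on this bundle, and its range at $x$ is $\mathcal A_x$.

Set $h(x)=\sum_{l=1}^cw_lw_l^*$, where $w_1,\ldots,w_c$ is an orthonormal basis of $\mathcal A_x$ for the unnormalized trace. This does not depend on the basis, so $h$ is a continuous section. If $\mathcal A_x=\bigoplus_iM_{a_i}\otimes1_{b_i}$, then $h(x)$ is the scalar $a_i/b_i$ on the $i$-th summand. So $h$ is selfadjoint and has finite spectrum.

Let $p\in\{2,3\}$. By (\ref{E_IsLarge}) and Proposition~\ref{P_Scalar}, there is $x\in\Omega_n(\ph)$ over $T_{n,p}$ at which all the ratios $a_i/b_i$ are equal. Write their value as $a/b$ in lowest terms. Then $a_i=am_i$ and $b_i=bm_i$ for positive integers $m_i$, and
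\[
c=\sum_ia_i^2=a^2\sum_im_i^2,\qquad p^{k(n)}=\sum_ia_ib_i=ab\sum_im_i^2.
\]
So $c$ divides $p^{2k(n)}$. Since this holds for both $p=2$ and $p=3$, we get $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Main}]
Apply Proposition~\ref{P_ASH} with $G$ trivial and $X$ a point. Then $K_0(A)=\Z[1]$, $K_1(A)=0$, and $A$ has a unique tracial state. The trace shows that the order on $K_0(A)$ is the usual one. So $\Ell(A)\cong\Ell(\cZ)$. The two properties are Propositions \ref{P_Compact} and~\ref{P_Index}.
\end{proof}

For the other two theorems we use the following observation. In a system satisfying Proposition \ref{P_ASH}(\ref{P_ASH_Form}), let $T$ be a component of $X_n$. The map $C(X)\subset A_1\to\Gamma(\cC_n|_T)$ is homotopic to $f\mapsto f\otimes1$. By evaluating at a point of $Y_n$, we see that
\begin{equation}\label{E_RatInj}
K^*(X)\otimes\Q\longrightarrow K_*(\Gamma(\cC_n|_T))\otimes\Q\quad\text{is injective}.
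\end{equation}

\begin{proof}[Proof of Theorem~\ref{T_Prescribed}]
Embed $G$ in a unitary group $U(m)$, and set $X=U(m)\times(S^2)^{G'}$. Then $K^*(X)$ is finitely generated and torsion free. The group $G'$ acts on $X$ by permuting the spheres, and this action is faithful on $K^0(X)$. Let $G$ act by left translation on $U(m)$ and through $\kappa$ on the spheres. This action is free, and the homeomorphisms given by $g$ and $\kappa(g)$ are homotopic. Apply Proposition~\ref{P_ASH}.

The map $C(X)\to A$ is an isomorphism on K-theory, under which the trace corresponds to the rank. The actions of $G'$ on the algebras $C(X)\otimes B_n$ commute with the connecting maps up to homotopy. So the action of $G'$ on $K_*(A)=K^*(X)$ preserves the positive cone, as well as the unit and the pairing with the trace. This embeds $G'$ in $\Aut(\Ell(A))$, with $(\gamma_g)_*=\kappa(g)$.

Let $\alpha\in\Aut(A)$. Apply Lemma~\ref{L_K} to a finite generating set of $K^*(X)$, and use (\ref{E_RatInj}). Since the trace is unique, we find that
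\begin{equation}\label{E_Ell}
\alpha_*=\kappa(\omega_T(\alpha))\quad\text{for all large $n$ and all components $T$ of $X_n$}.
\end{equation}
Define $\omega(\alpha)$ to be the limit of $\omega_{T_{n,2}}(\alpha)$ along a fixed free ultrafilter. By Proposition~\ref{P_Omega}, this is a homomorphism with $\omega\circ\gamma=\id_G$. By (\ref{E_Ell}), we have $\alpha_*=\kappa(\omega(\alpha))$.

Suppose that $\kappa$ is injective, that $\alpha$ is in a compact subgroup, and that $\omega(\alpha)=1$. Then $\alpha_*=\id$. So (\ref{E_Ell}) shows that the hypothesis of Proposition~\ref{P_Compact} holds, and $\alpha=\id_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Blackadar}]
Let $G$ be cyclic of order four, with generator $g$. Let it act on $X=S^1\times S^2$ by $g(z,y)=(iz,-y)$. This action is free. Take $A$ from Proposition~\ref{P_AH}, and set $F=(\gamma_g)_*$. Since $g^2$ is homotopic to $\id_X$, the automorphism $\gamma_g^2$ acts trivially on $K_*(A_n)$ for every $n$. As the trace is unique, $F\circ F=\id$.

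Let $\eta\in K^0(X)$ be the pullback of the Bott element of $S^2$. The antipodal map has degree $-1$, so $g$ sends $\eta$ to $-\eta$. Suppose $\alpha_*=F$. By Lemma~\ref{L_K} and (\ref{E_RatInj}), if $n$ is large and $T$ is a component of $X_n$, then $\omega_T(\alpha)$ also sends $\eta$ to $-\eta$. Thus $\omega_T(\alpha)$ is $g$ or $g^{-1}$, and $\omega_T(\alpha^2)=g^2\neq1$. By Proposition~\ref{P_Omega}, $\alpha^2$ is not inner. In particular $\id_A$ does not induce $F$, so $F$ has order two, and $\gamma_g$ has order four.
\end{proof}

\begin{rmk}
The algebra in Theorem~\ref{T_Main} is not the reduced crossed product of a unital $C^*$-algebra by any discrete group which has a nontrivial abelian or finite quotient. An abelian quotient would give a nontrivial dual action, and a finite quotient would give a proper subalgebra of finite index.

The invariant can be very symmetric while the algebra is not. Take $G$ trivial and $X=(S^1)^m$ in Proposition~\ref{P_ASH}. Both numbered conclusions of Theorem~\ref{T_Main} still hold. The proof of Theorem~\ref{T_Prescribed} shows that $\Aut(\Ell(A))$ contains $\operatorname{GL}_m(\Z)$, and that every automorphism of $A$ acts trivially on $\Ell(A)$.
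\end{rmk}

Our construction relies on the twisting which Villadsen used to produce higher stable rank, whereas the algebra in \cite{HP} has stable rank one.

\begin{qst}
Are there algebras as in Theorem~\ref{T_Main}, or as in Theorem~\ref{T_Blackadar}, which have stable rank one?
\end{qst}

One cannot hope to remove all outer automorphisms: by \cite{Ph}, the outer automorphism group of an infinite dimensional simple separable unital $C^*$-algebra is always uncountable. Our proof does not rule out elements of finite order in that group.

\begin{qst}
Is there an infinite dimensional simple separable unital $C^*$-algebra whose outer automorphism group is torsion free?
\end{qst}

\end{document}
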